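\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\DD}{\mathbb D}
\newcommand{\maA}{\mathcal A}
\newcommand{\maC}{\mathcal C}
\newcommand{\maD}{\mathcal D}
\newcommand{\maE}{\mathcal E}
\newcommand{\maF}{\mathcal F}
\newcommand{\maN}{\mathcal N}
\newcommand{\maS}{\mathcal S}
\newcommand{\maT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dvol}{\operatorname{dvol}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
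\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Invertibility of the Hodge Laplacian on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which manifolds carry a complete Riemannian metric whose Hodge Laplacian is invertible on $L^2$-forms of every degree. Let $M$ be an open, oriented manifold of dimension $n\ge3$, with finitely many ends if $n\equiv1\pmod 4$. We prove that $M$ has such a metric if, and only if, all intersection numbers of compact cycles in $M$ vanish and all closed oriented hypersurfaces have signature zero. Thus the two classical obstructions in Lott's zero-in-the-spectrum question are the only topological ones. In particular, every contractible manifold of dimension at least three has such a metric. The homology of $M$ need not be finitely generated. The proof uses inner products on forms that do not come from a Riemannian metric, and then returns to Riemannian metrics by homogenization.
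\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a complete Riemannian manifold and let $\Delta:=dd^*+d^*d$ act on its square integrable forms. On functions, $\Delta$ is invertible exactly when a Poincar\'e inequality holds. Ammann, Gro\ss e and Nistor \cite{AGN} proved such an inequality on manifolds with boundary, bounded geometry and finite width. They also noted the link with the zero-in-the-spectrum question of Lott \cite{Lott}, who asked whether $\Delta$ always fails to be invertible in some degree. Lott showed that it does on surfaces, and Farber and Weinberger \cite{FW} found counterexamples in all dimensions $\ge6$. This leaves the following \textbf{Main Question}:
\begin{quotation}
``Which manifolds carry a complete metric for which $\Delta$ is invertible on forms of all degrees?''
\end{quotation}
For such a metric, the equation $\Delta u=f$ is well posed for every $L^2$-form $f$.

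A closed manifold has no such metric. For an open, oriented manifold $M$ of dimension $n$, two conditions are known to be necessary:
\begin{enumerate}
\item[(I)] The natural map $H^*_c(M;\RR)\to H^*(M;\RR)$ is zero. Equivalently, all intersection numbers of compact cycles in $M$ vanish.
\item[(S)] Every closed, oriented hypersurface in $M$ has signature zero.
\end{enumerate}
The first goes back to Anderson \cite{Anderson}. The second comes from Roe's partitioned manifold index theorem \cite{Roe}, and is void unless $n\equiv1\pmod4$. Our main result is that these conditions are sufficient.

\begin{theorem}\label{thm.main}
Let $M$ be a connected, oriented, non-compact smooth manifold without boundary, of dimension $n\ge3$. If $n\equiv1\pmod4$, assume that $M$ has finitely many ends. Then $M$ carries a smooth complete Riemannian metric whose Hodge Laplacian is invertible on $L^2$-forms of all degrees if, and only if, $M$ satisfies {\rm(I)} and {\rm(S)}.
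\end{theorem}

We make no other finiteness assumption on the topology of $M$. By Lott's result on surfaces, the theorem is false for $n=2$. The conditions are easy to check, and give for instance the following.

\begin{corollary}\label{cor.main}
Let $n\ge3$. A complete metric with invertible Hodge Laplacian exists
\begin{enumerate}[\rm(i)]
\item on every contractible $n$-manifold;
\item on every connected open subset of $\RR^n$, provided that $n\not\equiv1\pmod4$;
\item on $N^{n-1}\times\RR$, with $N$ closed, connected and oriented, if, and only if, $N$ has signature zero;
\item on a connected, open, oriented $3$-manifold if, and only if, every closed, connected, orientable surface in it separates.
\end{enumerate}
\end{corollary}

Part (i) includes the Whitehead manifold and every exotic $\RR^4$. It also includes the universal cover of every closed aspherical manifold of dimension $\ge3$. Our metrics are not invariant under deck transformations and we do not control their curvature, so Gromov's conjecture on such covers \cite{Gromov} is not affected.

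The closest earlier results are those of Farber and Weinberger \cite{FW} and their extension by Higson, Roe and Schick \cite{HRS}. There the metric is periodic, and the manifold is built by attaching cells so as to cancel its $L^2$-homology. In dimension three, Zung \cite{Zung} and Abdurrahman, Adve, Giri, Lowe and Zung \cite{AAGLZ} constructed large closed manifolds with uniform spectral gaps on forms, again by choosing the topology. In our problem the manifold is given and only the metric may vary.

The proof has three ingredients. The first is the use of inner products on forms that are compatible with Poincar\'e duality but are not induced by a Riemannian metric. They allow us to change the norm of one cohomology class, and of its dual, without disturbing the others. We return to Riemannian metrics by lamination, a method due to Murat and Tartar \cite{Tartar}. The second ingredient is topological: conditions (I) and (S) yield a system of disjoint submanifolds that carries the homology of $M$ in low degrees out to infinity. These two ingredients deal with all classes except the constant function and its dual. For those we construct a metric on $\RR^3$ whose cross-sections are rapidly stirred by randomly chosen braids.

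One case is left open, that of $n\equiv1\pmod4$ with infinitely many ends. The restriction enters only in the algebraic Lemma~\ref{lem.complement}.

Section~\ref{sec.weighted} introduces weighted metrics and proves the approximation result. Section~\ref{sec.top} contains the topology, including the necessity of (I) and (S). The metric on $\RR^3$ and its Poincar\'e inequalities are the subject of Section~\ref{sec.model}. We complete the proof of Theorem~\ref{thm.main} in Section~\ref{sec.inv}.

\section{Weighted metrics}\label{sec.weighted}

\emph{Throughout the paper, $M$ is a connected, oriented, open manifold of dimension $n=m+1\ge3$.} Forms are real and $d$ is taken in the sense of distributions. For an operator $K$ of degree $-1$ we write $[d,K]:=dK+Kd$. Identities involving $d$ are meant on compactly supported forms $\omega$ with $\omega,d\omega\in L^2$. We set $(\alpha,\beta):=\int\alpha\wedge\beta$, and $T^t$ denotes the transpose of $T$ for this pairing.

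\subsection{Definition of weighted metrics}

A \emph{rough metric} is a measurable Riemannian metric that is locally bounded above and below.

\begin{definition}\label{def.weighted}
A \emph{weighted metric} $\fg$ is a measurable family of inner products $\<\,,\>$ on the spaces $\Lambda^kT_x^*M$, with values in $\Lambda^nT^*_xM$, that is locally bounded above and below, and such that the operator $*$ defined by $\alpha\wedge*\beta=\<\alpha,\beta\>$ is an isometry. We set $\|\alpha\|^2:=\int\<\alpha,\alpha\>$. A \emph{contraction} of $\fg$ is a bounded operator $H$ of degree $-1$ with $[d,H]=1$.
\end{definition}

Rough metrics are weighted metrics. Since $*$ is an isometry, $|(\alpha,\beta)|\le\|\alpha\|\|\beta\|$ and $\|T^t\|=\|T\|$. A contraction of $\fg$ is also a contraction of every uniformly equivalent weighted metric. Pairing $\alpha=dH\alpha+Hd\alpha$ with $*\alpha$, we obtain, for compactly supported $\alpha$,
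\begin{equation}\label{eq.apriori}
\|\alpha\|^2\le c\,\big(\|d\alpha\|^2+\|d{*}\alpha\|^2\big),\qquad c=2\|H\|^2.
\end{equation}

\begin{example}[Reweighting]\label{ex.reweight}
Let $g$ be a rough metric and let $V=L\times Q\subset M$ be a compact region, where $L$ is a manifold of dimension $l\ge1$ and $Q$ is a cube. We call the sets $L\times\{y\}$ the \emph{leaves}. At a point of $V$, let $F_-$ be the space of forms annihilated by every vector tangent to the leaf. Let $F_0\supset F_-$ be the space of forms annihilated by the tangent $l$-vector of the leaf. Outside $V$, let $F_-=0$ and let $F_0$ contain all forms. The spaces $F_-$ and $F_0$ are annihilators of each other for the wedge pairing.

We call the forms in $F_-$ \emph{light}, and those orthogonal to $F_0$ \emph{heavy}. Given a function $\theta\ge1$ on $V$, we multiply the norm of the heavy component of a form by $\theta$ and that of the light component by $\theta^{-1}$. The Hodge star of $g$ exchanges these components, so the result is a weighted metric. Its pointwise norm is equivalent, uniformly in $\theta$, to
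\begin{equation}\label{eq.filtered}
\theta^{-1}|\omega|_g+\dist_g(\omega,F_-)+\theta\dist_g(\omega,F_0).
\end{equation}
\end{example}

\subsection{Approximation by Riemannian metrics}

For a compact set $X$, let $c(\fg,X)$ be the best constant in \eqref{eq.apriori} for forms supported in $X$. The next lemma is a version of the lamination formula \cite{Tartar}. It uses the div-curl lemma \cite{RRT}: if $\alpha_k\to\alpha$ and $\beta_k\to\beta$ weakly in $L^2$, and $d\alpha_k$ and $d\beta_k$ are bounded in $L^2$, then $\alpha_k\wedge\beta_k\to\alpha\wedge\beta$ as distributions.

\begin{lemma}\label{lem.laminate}
We have $\limsup_k c(\fg_k,X)\le c(\fg,X)$ in each of the following cases.
\begin{enumerate}[\rm(a)]
\item The $\fg_k$ are uniformly equivalent to $\fg$ and converge to it almost everywhere.
\item We have $\fg_k=\fg$ outside a relatively compact open subset $U$ of a chart. On $U$, the forms $dx_J$ are orthogonal for $\fg_k$ and for $\fg$. For $\fg_k$ we have $\<dx_J,dx_J\>=w_J(kx_1)\,dx$, where the $w_J$ are periodic, with means $\bar w_J$, and $w_Jw_{J^c}=1$. For $\fg$ the corresponding weight is $\bar w_J$ if $1\notin J$, and $1/\bar w_{J^c}$ if $1\in J$.
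\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha_k$ be supported in $X$, with $\|\alpha_k\|_k=1$ and with $d\alpha_k$ and $d{*_k}\alpha_k$ bounded. Passing to a subsequence, $\alpha_k\to\alpha$ and $*_k\alpha_k\to\beta$ weakly. By the div-curl lemma, $(\alpha,\beta)=1$. It is therefore enough to show that $\beta=*\alpha$, and that $\|\gamma\|\le\liminf\|\gamma_k\|_k$ whenever closed forms $\gamma_k$ converge weakly to $\gamma$. Both statements are clear in case (a), and outside $U$ in case (b).

On $U$, let $1\notin J$. The form $w_J(kx_1)dx_{J^c}$ is closed. Hence, if $\gamma_k\to\gamma$ weakly and $d\gamma_k$ is bounded, then $w_J(kx_1)\gamma_{k,J}\to\bar w_J\gamma_J$ weakly. Applied to $\alpha_k$, this shows that the $J^c$-components of $\beta$ and $*\alpha$ agree. Applied to $*_k\alpha_k$, it shows that their $J$-components agree. For the second statement, let $\phi$ be a test function and use
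\[
w_J\gamma_{k,J}^2\ge2w_J\gamma_{k,J}\phi-w_J\phi^2\quad(1\notin J),\qquad
w_J\gamma_{k,J}^2\ge2\gamma_{k,J}\phi-w_{J^c}\phi^2\quad(1\in J).
\]
We integrate, pass to the limit, and optimize in $\phi$.
\end{proof}

\begin{proposition}\label{prop.realize}
Let $\fg$ be obtained from a rough metric $g$ by reweighting on a locally finite family of regions with disjoint interiors, on which $g$ and $\theta$ are piecewise continuous. Assume that there is a smooth, proper function $\rho\ge0$, constant on all leaves, such that $|d\rho|_g$ is bounded. If $\fg$ has a contraction, then $M$ has a smooth complete Riemannian metric with invertible Hodge Laplacian.
\end{proposition}

\begin{proof}
We may assume that $|d\rho|_g\le1$. Up to a null set, divide each region into finitely many small open sets $U$. On each $U$, choose coordinates such that $\partial_1,\dots,\partial_l$ span the leaves and $g$ is within a factor $2$ of the Euclidean metric. By \eqref{eq.filtered} we may replace $g$ on $U$ by the Euclidean metric and $\theta$ by a constant.

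For $1\le\nu\le l$, let $g_\nu$ be the flat metric in which $\partial_\nu$ has length $\theta^{-2}$ and the other coordinate vectors have length one. Its weights are $w_J=\theta^2$ for $\nu\in J$ and $w_J=\theta^{-2}$ for $\nu\notin J$. Alternate these metrics periodically in $x_1$, giving each of $g_2,\dots,g_l$ the proportion $\theta^{-2}/l$ and $g_1$ the rest. For $1\notin J$, the mean $\bar w_J$ is comparable to $1$ if $J$ meets $\{2,\dots,l\}$, and equals $\theta^{-2}$ otherwise. The limit in Lemma~\ref{lem.laminate}(b) is thus equivalent to $\fg$, with constants depending only on $n$. We replace $\fg$ by this limit on all the sets $U$. It still has a contraction, so \eqref{eq.apriori} holds with some constant $c$.

Fix a large number $a$ and let $X_k:=\rho^{-1}[(k-1)a,(k+1)a]$. Treating the sets $U$ one at a time, we replace $\fg$ on each by a sufficiently fine laminate. Each step affects finitely many $X_k$, and each $X_k$ is affected by finitely many steps. By Lemma~\ref{lem.laminate}(b), we obtain a rough metric $g'$ with $c(g',X_k)<2c$ for all $k$. Since $d\rho$ vanishes on the leaves, $|d\rho|_{g'}\le2$. Hence $g'-\frac19d\rho^2$ is a rough metric, and we mollify it one chart at a time. By Lemma~\ref{lem.laminate}(a), this gives a smooth metric $g''\ge\frac19d\rho^2$ with $c(g'',X_k)<2c$ for all $k$. It is complete because $\rho$ is proper.

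Choose functions $\phi_k$ of $\rho$, supported in $X_k$, with $\sum\phi_k^2=1$ and $\sum|d\phi_k|^2\le Ca^{-2}$, where $C$ is universal. For $D:=d+d^*$ and compactly supported $\alpha$,
\[
\|\alpha\|^2\le2c\sum_k\|D(\phi_k\alpha)\|^2\le2c\,\big(\|D\alpha\|^2+Ca^{-2}\|\alpha\|^2\big).
\]
If $a^2\ge4cC$, then $\Delta=D^2\ge1/(4c)$.
\end{proof}

\section{The topology at infinity}\label{sec.top}

\subsection{Necessity of the two conditions}

Assume that $\Delta$ is invertible for a complete metric on $M$. A closed, compactly supported form $\alpha$ equals $d(d^*\Delta^{-1}\alpha)$, so it is exact. This is (I). Condition (I) implies that every closed, connected, oriented hypersurface $\Sigma$ separates $M$. If $n\equiv1\pmod4$, consider the odd signature operator of $M$. Its square is $\Delta$, so it is invertible. By the partitioned manifold index theorem \cite{Roe,Higson}, an invertible Dirac type operator on a complete, odd-dimensional manifold induces an operator of index zero on every compact separating hypersurface. Hence $\Sigma$ has signature zero, which is (S).

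\emph{From now on we assume that $M$ satisfies {\rm(I)} and {\rm(S)}, and that it has finitely many ends if $n\equiv1\pmod4$.} In the rest of this section, cohomology has rational coefficients.

\subsection{Splitting the cohomology of cross-sections}\label{ssec.split}

We exhaust $M$ by compact, connected submanifolds $M_0\subset M_1\subset\cdots$, each in the interior of the next. We take $M_0$ to be a ball, and we require that $E_j:=M\smallsetminus\operatorname{int}M_j$ have no compact component. Let $\Sigma_j:=\partial M_j$ and $W_j:=M_j\cap E_{j-1}$. Since each component of $\Sigma_j$ separates, each component of $E_j$ has connected boundary.

For a compact submanifold $X\subset M$ of codimension zero, the map $H^*(X,\partial X)\to H^*(X)$ factors through $H^*_c(M)\to H^*(M)$. Hence $H^*(X)\to H^*(\partial X)$ is injective. Its image is Lagrangian, by Poincar\'e duality. Let $A_j\subset H^*(\Sigma_j)$ be the image of $H^*(M_j)$. The Mayer--Vietoris map $H^*(\Sigma_j)\to H^{*+1}(M)$ vanishes for the same reason, so
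\begin{equation}\label{eq.MV}
H^*(\Sigma_j)=A_j+H^*(E_j)|_{\Sigma_j}.
\end{equation}

Let $\maF:=\varinjlim H^*(E_j)$ be the space of germs of classes at infinity. It is a module over $\maF^0$, the ring of locally constant functions on the space of ends. It carries the pairing $\<f,f'\>:=\int_{\Sigma_j}ff'$, for $j$ large. By (I), $\maN:=H^*(M)$ embeds in $\maF$, with quotient $H^{*+1}_c(M)$. This quotient has countable dimension. The subspace $\maN$ is isotropic, and by Poincar\'e duality the pairing identifies it with the full dual of $\maF/\maN$.

\begin{lemma}\label{lem.complement}
There is a graded, isotropic $\maF^0$-submodule $\maC$ with $\maF=\maN\oplus\maC$.
\end{lemma}

\begin{proof}
Let $\maC$ be any graded subspace with $\maC\cap\maN=0$. Then $\maN\to\maC^*$ is onto, so $\maC^\perp+\maN=\maF$. Moreover, $\maC^{\perp\perp}=\maC$. Indeed, an element outside $\maC+\maN$ pairs non-trivially with $\maN\cap\maC^\perp$, and a non-zero element of $\maN$ pairs non-trivially with $\maC^\perp$.

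Assume that $\maC$ is also an isotropic submodule. Let $h$ be homogeneous, and not of degree $m/2$ if $4$ divides $m$. Among the elements $f\in(h+\maN)\cap\maC^\perp$ of the same degree, choose one for which the ideal $\mathcal I(f):=\{u\in\maF^0\mid uf\in\maC\}$ is maximal under inclusion. Zorn's lemma applies here. Indeed, the conditions $f\in\maC^\perp$ and $uf\in\maC^{\perp\perp}$ prescribe values of the functional $f-h$ on $\maF/\maN$, and such a system has a solution as soon as its finite subsystems do.

We claim that $(\maC+\maF^0f)\cap\maN=0$. Suppose that $0\ne uf+c\in\maN$ with $c\in\maC$. Then $u\notin\mathcal I(f)$. So there is an open and closed set $U$ of ends on which $u$ is a non-zero constant, with $1_U\notin\mathcal I(f)$. After rescaling, $u=1$ on $U$. The element $f':=(1-u)f-c$ lies in $(h+\maN)\cap\maC^\perp$, and $\mathcal I(f')$ contains both $\mathcal I(f)$ and $1_U$. This contradiction proves the claim. The module $\maC+\maF^0f$ is isotropic, because $\<uf,f\>=0$ by degree or by antisymmetry. Letting $h$ run through a countable set, we obtain the required complement in all degrees, except in degree $m/2$ when $4$ divides $m$.

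That degree is orthogonal to the others, and \emph{we now restrict all spaces to it}. There are finitely many ends $e$. Choose $j$ such that they correspond to the components $E_e$ of $E_j$, and let $V_e:=H^{m/2}(\partial E_e)$. By (S), $V_e$ comes from a unimodular lattice of signature zero, so it has a rational Lagrangian. Let $K_e\subset V_e$ be the image of $H_c^{m/2}(E_e)$. It is isotropic, and $K_e^\perp$ is the image of $H^{m/2}(E_e)$. Taking annihilators in \eqref{eq.MV} gives $A_j\cap\bigoplus K_e=0$.

We enlarge the $K_e$, one at a time, to Lagrangians $L_e$ with $A_j\cap\bigoplus L_e=0$. For the first end, $J:=V_1\cap(A_j+\sum_{e>1}K_e)$ is isotropic and meets $K_1$ trivially. In $K_1^\perp/K_1$, extend the image of $J\cap K_1^\perp$ to a Lagrangian, and let $L_1/K_1$ be a Lagrangian complement of it. Then $L_1\cap J=0$. We replace $K_1$ by $L_1$ and go on to the next end.

Now lift a complement of $K_e$ in $L_e$ to $H^{m/2}(E_e)$, and let $\maC'$ be the span of the germs of these lifts. It is an isotropic submodule. If a lift has the germ of a global class, then its boundary value lies in $A_j+\bigoplus K_e$, hence in $\bigoplus K_e$. Therefore $\maC'\cap\maN=0$. A class in $\maN':=\maN\cap\maC'^\perp$ has boundary value in $A_j\cap\bigoplus L_e=0$, so its restriction to each $E_e$ extends by zero to $M$. Thus $\maN'$ is a submodule. Choose a submodule $\maC''$ with $\maC'^\perp=\maN'\oplus\maC'\oplus\maC''$. Then $\maF=\maN\oplus\maC'\oplus\maC''$, so $\maN'$ is the dual of $\maC''$. For $c\in\maC''$, let $n(c)\in\maN'$ represent the functional $\<c,\cdot\,\>$. Then $\maC'\oplus\{c-\frac12n(c)\mid c\in\maC''\}$ is the required complement.
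\end{proof}

Let $B_j\subset H^*(\Sigma_j)$ consist of the boundary values of the classes on $E_j$ whose germ lies in $\maC$. It is isotropic, and $A_j+B_j=H^*(\Sigma_j)$ by \eqref{eq.MV}. So $B_j$ is a graded Lagrangian complement of $A_j$. Since $\maC$ is a module, $B_j$ is a direct sum over the components of $\Sigma_j$.

A class $x\in A_j$ extends to $W_j$, with boundary values $(ax,x)$ and $ax\in A_{j-1}$. A class $y\in B_{j-1}$ extends to $W_j$, with boundary values $(y,by)$ and $by\in B_j$. We take these extensions to be linear. Counting dimensions gives
\begin{equation}\label{eq.split}
H^*(\Sigma_j)=A_j\oplus B_j,\qquad H^*(W_j)=A_j\oplus B_{j-1}.
\end{equation}
The space $A_j^0$ consists of the constants. Hence $B^m_j$ is spanned by the top class of one component of $\Sigma_j$, and these components lead to one end. We fix a ray from the center $o$ of $M_0$ to that end, crossing each $\Sigma_j$ once, and we fix a tube around it.

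\subsection{Framed representatives}

We now realize the upper half of $B_j$ by disjoint submanifolds. We use maps to wedges of spheres, a device familiar from systolic geometry \cite{KS}.

\begin{proposition}\label{prop.wires}
For $1\le p\le m/2$ and $q:=m-p$, the following submanifolds exist.
\begin{enumerate}[\rm(a)]
\item In each $\Sigma_j$, closed, connected $p$-manifolds $Z$, with product neighborhoods $Z\times\RR^q$, whose Poincar\'e duals $[Z]$ form a basis of $B_j^q$.
\item If $p<m/2$, for each $Z\subset\Sigma_{j-1}$, a compact, connected $(p+1)$-manifold $Y\subset W_j$ with a product neighborhood $Y\times\RR^q$. Its dual class is a non-zero multiple of $[Z]\in B_{j-1}\subset H^*(W_j)$. Over a collar of $\partial W_j$, the set $Y\times\RR^q$ is a union of sets $Z'\times(\text{interval})\times\RR^q$, with $Z'$ as in {\rm(a)} and $\RR^q$ embedded in the cube $(-1,1)^q$ normal to $Z'$.
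\end{enumerate}
The neighborhoods in $\Sigma_j$ are pairwise disjoint, and so are those in $W_j$. All of them miss the tube around the ray.
\end{proposition}

\begin{proof}
If $m=2$, only (a) is needed, and a rational Lagrangian of a surface is spanned by disjoint simple closed curves. Otherwise $q\ge2$. Let $S$ be a finite wedge of $q$-spheres. We use the following standard facts \cite{Sullivan}. The rationalization $S_\QQ$ is the mapping telescope of the self-maps of $S$ that have degree $2,3,\dots$ on each sphere. Below degree $2q$, its homotopy lies in degrees $q$ and $2q-1$, and the $k$-invariant is given by the products of the classes of degree $q$.

Consider a component of $\Sigma_j$, and a basis of the corresponding summand of $B^q_j$. The products of the basis elements vanish and $m\le2q$. So they are induced by a map to $S_\QQ$, and a multiple of them is induced by a map to $S$. The preimages of regular values, one in each sphere, are disjoint framed submanifolds. Their codimension is at least two, so framed connected sums along arcs make each of them connected. This gives (a).

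For (b), let $W$ be a component of $W_j$, and let $\xi_l\in H^q(W)$ be the classes given by the manifolds $Z_l$ in its incoming boundary. After multiplication by an integer, each $\xi_l|_{\partial W}$ is dual to a union of parallel copies of manifolds from (a). We take all these copies to be disjoint. They define a map $f\colon\partial W\to S$ that depends only on the normal coordinates in each $Z\times\RR^q$ and is constant elsewhere. The $\xi_l$ extend $f$ to a map from $W$ to a product of spaces $K(\QQ,q)$.

Since $n\le2q$, the only obstruction to an extension $W\to S_\QQ$ arises for $n=2q$. It is a $(-1)^q$-symmetric matrix with entries $o_{lk}\in H^n(W,\partial W)=\QQ$. Changing the first extension by classes $\zeta_l\in H^q(W,\partial W)$ adds $\zeta_l\xi_k+\xi_l\zeta_k+\zeta_l\zeta_k$ to $o_{lk}$. The last term vanishes by (I). The $\xi_k$ are linearly independent, so we can arrange that $\zeta_l\xi_k=-o_{lk}/2$. This removes the obstruction. Thus $f$ extends to a map $W\to S$ after composition with a self-map of $S$. We take preimages of regular values and make them connected as before.

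Finally, general position makes the submanifolds for different $p$ disjoint from each other and from the ray, and we push them out of the tube.
\end{proof}

\section{Poincar\'e inequalities on a model space}\label{sec.model}

\subsection{The model metric and the idea of the proof}

Let $S:=\CC\cup\{\infty\}$, with its standard conformal structure $c_0$ and round area form $\sigma$. For $k\ge1$, let $D_k$ be the disc with center $k$ and radius $\varrho_k:=\frac14\exp(-k^{3/4})$. Let $D_0$ be the unit disc with center $-2$. Fix a smooth, radial, non-negative $2$-form of integral one supported in $\{|z|<\frac12\}$. For $k\ge1$, let $\omega_k$ be its image under the similarity from the unit disc onto $D_k$. For $j\ge1$ we set
\[
N:=2^j,\qquad\Lambda_j:=\{N,\dots,4N-1\},\qquad\delta:=N^{-3/4},\qquad\mu_j:=\delta\sum_{k\in\Lambda_j}\omega_k,
\]
and we let $\mu_0:=0$. In polar coordinates on $\RR^3$, consider the rough metric $dt^2+h_t$, where $h_t$ has conformal structure $c_t$ and area form $\mu_j+r(t)^2\sigma$ for $j\le t<j+1$.

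\begin{theorem}\label{thm.model}
There are numbers $\varepsilon_j>0$ and conformal structures $c_t$, piecewise constant in $t$ and standard on $D_0$ and for $t<1$, with the following property. Let $0<r\le1$ be continuous, with $r(t)=t$ near $0$ and $r\le\varepsilon_j$ on $[j,j+1]$ for $j\ge1$. Then $dt^2+h_t$ has a contraction.
\end{theorem}

\begin{remark}[Idea of the proof]
Almost all of the volume lies in the thin cylinders over the discs $D_k$, and it grows exponentially. The rest of the space is shrunk, as in \cite{CdV}. We need a Poincar\'e inequality for functions and a bound for $\int\alpha\wedge d\alpha$. Permuting the discs rapidly couples all the cylinders to each other, which gives the first. The permutations also make the cylinders link, and linking contributes to $\int\alpha\wedge d\alpha$. Random twists make these contributions cancel.
\end{remark}

\subsection{Conformal structures on the sphere}

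\emph{In this subsection $j$ is fixed, and $C$ denotes constants independent of $j$.} Let $D$ be the union of the $D_k$, $k\in\Lambda_j$. We call $c=\phi^*c_0$ \emph{admissible} if $\phi$ is an orientation preserving diffeomorphism that is the identity on $D_0$ and permutes the discs of $D$ by similarities. For a $2$-form $\beta\in H^{-1}(S)$ of integral zero, let $P_c\beta$ be its coexact primitive, that is, the primitive of least norm $\|\cdot\|_c$. We write $P_0:=P_{c_0}$.

We call such a $\beta$ \emph{concentrated} if it is supported in the support of $\mu_j$. Its masses $I_k$ on the discs then form a vector $I$ with $\sum I_k=0$. We write $\beta=I\omega+\beta^\circ$, where $I\omega:=\sum I_k\omega_k$. Let $[\beta]$ be the best constant in $|\int u\beta^\circ|\le[\beta]\,\|du\|_{L^2(D)}$, and let $\|\beta\|_{\mu}^2:=\int(\beta/\mu_j)^2\mu_j\in[0,\infty]$.

\begin{lemma}\label{lem.sphere}
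Let $c$ be admissible and let $\beta$ be concentrated.
\begin{enumerate}[\rm(a)]
\item $|I|+[\beta]\le C\delta^{1/2}\|\beta\|_\mu$.
\item If $\beta=d\eta$, then $|I|\le C\delta^{1/2}\|\eta\|_c$ and $[\beta]\le C\|\eta\|_c$.
\item $\|P_c\beta^\circ\|_c\le[\beta]$ and $\|P_c\beta\|_{L^2(D)}\le C(|I|+[\beta])$.
\item $\|P_c(I\omega)\|^2_c$ depends only on $I$ and on the permutation induced by $\phi$. Its average over all permutations is at most $C\delta^{-1}|I|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Transporting by $\phi$, we may assume that $c=c_0$. With $U_k:=\int u\omega_k$, we have $\int u\beta^\circ=\sum_k\int_{D_k}(u-U_k)\beta$. Part (a) follows from the Cauchy--Schwarz inequality and the scale invariant Poincar\'e inequality on $D_k$. For the bound on $[\beta]$ in (b), cut $u-U_k$ off inside $D_k$ and integrate by parts. For the bound on $I$, test against the logarithmic cutoff that equals $1$ on $D_k$ and vanishes for $|z-k|\ge\frac12$. Its energy is at most $C\delta$.

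The first inequality in (c) holds by duality. On $D_k$, the contribution of $\omega_l$ to $P_0(I\omega)$ is $\frac{I_l}{2\pi}d\arg(z-l)$ for $l\ne k$. Hence $\|P_0(I\omega)\|_{L^2(D_k)}\le C|I_k|+C\varrho_k|I|$, and $\sum\varrho_k^2<\infty$. This gives the second inequality.

Finally, $\|P_0(I\omega)\|^2=\sum G_{kl}I_kI_l$, where $2\pi G_{kl}=-\log|k-l|$ for $k\ne l$ and $2\pi G_{kk}=k^{3/4}+O(1)$. Since $\sum I_k=0$, the average in (d) is $|I|^2$ times the difference of the mean diagonal and the mean off-diagonal entries.
\end{proof}

Write $P_0\beta-P_c\beta=d\varphi_\beta$. The integral of the product of two coexact $1$-forms vanishes, so
\begin{equation}\label{eq.Theta}
\Theta_c(\beta,\beta'):=\int_SP_0\beta\wedge P_c\beta'=-\int_S\varphi_\beta\,\beta'=-\int_S\varphi_{\beta'}\,\beta .
\end{equation}
In particular, $\Theta_c$ is symmetric.

\begin{lemma}\label{lem.rounding}
Every permutation of $\Lambda_j$ comes from an admissible $c$ such that $|\Theta_c(\beta,d\eta)|\le C\|\beta\|_\mu\|\eta\|_c$ whenever $\beta$ and $d\eta$ are concentrated.
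\end{lemma}

\begin{proof}
Start with any admissible $c$ for the given permutation. Let $\psi$ be a Dehn twist, supported away from the discs, about a curve that encloses the discs $D_k$ with $k\in J\subset\Lambda_j$. For concentrated $\beta'$ we have $P_{\psi^*c}\beta'=\psi^*P_c\beta'$. This form differs from $P_c\beta'$ by the differential of a function that is constant on both sides of the twist and jumps by $\pm\sum_JI'_k$. Hence replacing $c$ by $\psi^*c$ adds $\pm(\sum_JI_k)(\sum_JI'_k)$ to $\Theta_c(\beta,\beta')$. Using sets $J$ with one or two elements, we can add any symmetric integer matrix.

Represent $\Theta_c(I\omega,I'\omega)$ by a real symmetric matrix. Round its entries on and above the diagonal to neighboring integers, independently and so that each error has mean zero. The symmetric error matrix $X$ satisfies $\mathbb E\operatorname{tr}X^4\le CN^3$, because only closed walks with at most three distinct vertices contribute. So $\|X\|\le CN^{3/4}$ for some choice, and after twisting we have $|\Theta_c(I\omega,I'\omega)|\le C\delta^{-1}|I||I'|$. By \eqref{eq.Theta} and Lemma~\ref{lem.sphere}(c),
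\[
|\Theta_c(\beta,\beta')|\le C\delta^{-1}|I||I'|+C\big(|I|+[\beta]\big)\big(|I'|+[\beta']\big).
\]
We conclude by Lemma~\ref{lem.sphere}(a) and (b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm.model}}

Divide $[j,j+1]$ into many equal intervals. On each of them, let $c_t$ run through the structures of Lemma~\ref{lem.rounding}, one for each permutation, spending equal time on each. If the intervals are short enough, then every $H^1$-function $I(t)$ with $\sum I_k=0$ satisfies
\begin{equation}\label{eq.mix}
\int_j^{j+1}\|P_{c_t}(I\omega)\|^2_{c_t}\,dt\le C\delta^{-1}\int_j^{j+1}|I|^2\,dt+\delta\int_j^{j+1}|\dot I|^2\,dt .
\end{equation}
To see this, replace $I$ by its mean on each interval, use Lemma~\ref{lem.sphere}(d), and bound the error by the Poincar\'e inequality on the interval.

\smallskip\noindent\emph{Step 1: functions.} Let $du\in L^2$ and let $\maD_j$ be the energy of $u$ on $S\times[j,j+1]$. Let $U(t)$ have the entries $\int u\omega_k$, $k\in\Lambda_j$, and let $U^\circ$ be $U$ minus the mean of its entries. Then $\delta\int|\dot U|^2\le\maD_j$ and
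\[
|U^\circ|^2=\int_Su\,U^\circ\omega\le\|d_Su\|_{c_t}\|P_{c_t}(U^\circ\omega)\|_{c_t}.
\]
By \eqref{eq.mix}, the number $x:=\delta\int|U^\circ|^2$ satisfies $x\le\maD_j^{1/2}(Cx+\maD_j)^{1/2}$, so $x\le C\maD_j$. Hence there is a constant $u_j$ with
\[
\sup_{j\le t\le j+1}\ \delta\sum_{k\in\Lambda_j}|U_k(t)-u_j|^2\le C\maD_j .
\]
The Poincar\'e inequality on the discs gives $\iint|u-u_j|^2\mu_j\,dt\le C\maD_j$. The Poincar\'e inequality on $S$ gives the same bound for $\sigma$ in place of $\mu_j$, with a constant that depends on $j$ but not on $r$. For small $\varepsilon_j$, we thus have $\|u-u_j\|^2\le C\maD_j$ on $S\times[j,j+1]$.

This slab has volume comparable to $2^{j/4}$. Since $\Lambda_j\cap\Lambda_{j+1}$ has $2N$ elements, we have $2^{j/4}|u_j-u_{j+1}|^2\le C(\maD_j+\maD_{j+1})$. Therefore $u_j$ has a limit $u_\infty$, and summing a geometric series gives $\sum2^{j/4}|u_j-u_\infty|^2\le C\|du\|^2$. We conclude that $u-u_\infty\in L^2$. So every closed $1$-form in $L^2$ has a primitive in $L^2$.

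\smallskip\noindent\emph{Step 2: one-forms.} Let $\alpha=a+f\,dt$ be smooth with compact support, and write $d\alpha=\beta+dt\wedge\eta$. Then $\beta=d_Sa$ and $\dot\beta=d_S\eta$. An integration by parts gives $\int\alpha\wedge d\alpha=\int dt\int_Sa\wedge(\dot a-2\eta)$. Write $a=P_0\beta+d_S\varphi$. The terms that contain $\varphi$ add up to $\frac{d}{dt}\int_S\varphi\beta$, and $\int_S\varphi\beta\to0$ as $t\to0$. Hence
\[
\int\alpha\wedge d\alpha=-2\sum_{j\ge0}q_j,\qquad q_j:=\int_j^{j+1}dt\int_SP_0\beta\wedge\eta .
\]
We claim that $|q_j|\le C\|d\alpha\|^2_{L^2(S\times[j,j+1])}$ if $\varepsilon_j$ is small enough. For $j=0$ this is clear, since $\|P_0\beta\|\le Cr\|\beta\|_{h_t}$.

Let $j\ge1$. Consider all pairs $(\beta,\eta)$ in $L^2$ of the slab with $\dot\beta=d_S\eta$ and $\int_S\beta=0$. Let $\maE_\varepsilon$ be the squared norm of $\beta+dt\wedge\eta$ for the constant function $r=\varepsilon$. As $\varepsilon$ decreases to $0$, it increases to $\maE_0=\int(\|\beta\|_\mu^2+\|\eta\|^2_{c_t})\,dt$. If $\maE_0<\infty$, then $\beta$ and $d_S\eta$ are concentrated for almost all $t$. By \eqref{eq.Theta},
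\[
\int_SP_0\beta\wedge\eta=\int_SP_{c_t}\beta\wedge\eta+\Theta_{c_t}(\beta,d_S\eta).
\]
Lemma~\ref{lem.sphere} and \eqref{eq.mix} give $\int\|P_{c_t}\beta\|^2\le C\maE_0$. With Lemma~\ref{lem.rounding}, we obtain $|q_j|\le C\maE_0$.

If $(\beta,\eta)$ is bounded in $L^2$, then $P_0\beta$ is bounded in $H^1$ of the slab. So $q_j$ is continuous along weakly convergent sequences. A sequence with $\maE_{\varepsilon}\le1$ and $\varepsilon\to0$ has a weakly convergent subsequence, and the limit satisfies $\maE_0\le1$. It follows that $|q_j|\le2C\maE_\varepsilon$ for small $\varepsilon$. This proves the claim, and hence $|\int\alpha\wedge d\alpha|\le C\|d\alpha\|^2$.

\smallskip\noindent\emph{Step 3: conclusion.} Since $t$ is proper and $|dt|=1$, smooth compactly supported forms are dense in the domain of $d$. Thus $d^*=\pm{*}d{*}$, and $*d$ is self-adjoint on $1$-forms. By Step 2 and the spectral theorem, the non-zero spectrum of $*d$ is bounded away from $0$. So $d$ has closed range on $1$-forms. The $L^2$-complex is exact in degree $0$, since the volume is infinite, and in degree $1$, by Step 1. Taking adjoints and applying $*$, we see that it is exact in degrees $2$ and $3$. An exact Hilbert complex has a contraction \cite{BL}. \qed

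\section{Invertibility of the Hodge Laplacian}\label{sec.inv}

\emph{We keep the notation of Section~\ref{sec.top}, now with real coefficients.}

\begin{remark}[Idea of the proof]
If the cross-sections of $M$ are very small, then the equation $d\alpha=\omega$ reduces to a recursion on their cohomology. By \eqref{eq.split}, this recursion is solved from infinity inwards on $A_j$, and from the center outwards on $B_j$. The solution is bounded if norms grow along $A_j$ and decay along $B_j$. Shrinking the cross-sections produces growth in degrees above $m/2$ and decay in degrees below $m/2$. This is wrong for the lower half of $A_j$ and for the upper half of $B_j$, which are dual to each other. We correct both at once by reweighting along the submanifolds of Proposition~\ref{prop.wires}. Only $A^0$ and $B^m$ remain, and for them we use the model of Section~\ref{sec.model}.
\end{remark}

\subsection{Construction of the weighted metric}

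We first choose a smooth function $r\colon\RR\to(0,1]$. With $t(s):=\int_{-\infty}^sr$, we require the following:
\begin{itemize}
\item $r=t$ near $-\infty$, $r'/r$ is bounded, and $t(s)\to\infty$ as $s\to\infty$;
\item $\lambda(s):=1/(s\,r(s))$ is non-decreasing for $s\ge1$ and tends to infinity;
\item $r(s)\le\varepsilon_j$ whenever $j\le t(s)\le j+1$ and $j\ge1$.
\end{itemize}
To obtain it, start from a large value $\lambda(1)$ and let $\lambda$ grow proportionally to $s$, except on a sequence of intervals on which $\lambda$ is constant and $t$ increases by one. The periods of growth contribute at most $1/\lambda(1)$ to $t$. We begin the $j$-th constant period only once $1/\lambda\le\min\{\varepsilon_1,\dots,\varepsilon_{j+1}\}$, and we smooth the corners.

Next, we cut $M$ along each $\Sigma_j$ and insert many copies of $\Sigma_j\times[0,1]$. We also write $M_0\smallsetminus\{o\}$ as an infinite union of copies of $S^m\times[0,1]$. After renumbering, $M\smallsetminus\{o\}$ is a union of cobordisms $W_i$ from $\Sigma_{i-1}$ to $\Sigma_i$, $i\in\ZZ$, and \eqref{eq.split} holds for all $i$. The original cobordisms receive indices $2\le i_1<i_2<\cdots$, to be chosen below. We call these indices \emph{exceptional}.

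Choose a Morse function $s$ with $W_i=s^{-1}[i-1,i]$. We take it to be the product coordinate on the non-exceptional $W_i$, on the collars $N_i:=s^{-1}(i-\frac14,i+\frac14)$, and on the tube $\DD\times\RR$ around the ray. Here $\DD$ is a closed hemisphere of $S^m$. The manifolds $Y$ are products in the collars.

Let $g_0$ be a piecewise smooth metric that is the standard product on $\DD\times\RR$ and is the same product on all copies of a given $\Sigma_j\times[0,1]$. On each $W_i$ we multiply it by a small constant outside the tube, so that
\begin{equation}\label{eq.density}
\int|u(s)|\,(1+|ds|^2)\dvol_{g_0}\le C\int_\RR|u|\qquad\text{for all }u.
\end{equation}
This is possible because $n\ge3$. Indeed, both measures scale by positive powers of the constant, and their push-forwards under a Morse function have locally bounded densities.

For $Z\subset\Sigma_i$, the \emph{node} of $Z$ is $Z\times Q$, where $Q:=[-1,1]^q\times[i-\frac1{10},i+\frac1{10}]$. We shorten each $Y$ so that it ends on the faces of the nodes. The \emph{link} of $Y$ is $Y\times Q'$, where $Q':=[-1,1]^q$. In a non-exceptional $W_i$ we use links with $Y=Z\times(\text{interval})$, for all $p\le m/2$. The \emph{$p$-wire} is the union of the nodes and links with $\dim Z=p$. Thus only the $(m/2)$-wire has gaps, and they occur at the exceptional indices. We set
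\begin{equation}\label{eq.metric}
g:=r(s)^2g_0,\qquad\theta_p:=s^{1/4}\,r(s)^{p-m/2}.
\end{equation}
Let $\fg$ be obtained from $g$ by reweighting the $p$-wire by $\theta_p$, for $1\le p\le m/2$. The leaves are the copies of $Z$ in the nodes and the copies of $Y$ in the links. The $L^2$-norm of a $k$-form for $g$ is its $L^2$-norm for $g_0$ with the factor $r^{n/2-k}$ inserted.

We write $C_i$ for non-decreasing sequences that depend only on the number of exceptional indices $\le i+c$, for some fixed $c$. An operator $T$ is \emph{local} if
\[
\|T\omega\|_{L^2(W_i,g_0)}\le C_i\sum_{|k-i|\le c}\|\omega\|_{L^2(W_k,g_0)} .
\]
We make the same choices on all copies of a product cobordism. Hence the finitely many sequences $C_i$ that occur below take values that do not depend on the lengths of the gaps $i_{j+1}-i_j$, once these are large. We may therefore choose the $i_j$ successively so large that
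\begin{equation}\label{eq.sparse}
i_j\ge2^j\qquad\text{and}\qquad C_i^2\le C\lambda(i)\quad\text{for all }i\ge1.
\end{equation}
Since $\sum_{i\ge1}r(i)=\infty$, we may also assume that there is a smooth function $\rho$ of $s$ that vanishes near $-\infty$, tends to $\infty$, increases only where $|s-i|<\frac1{10}$ for some $i$, and satisfies $|d\rho|_g\le1$. It is constant on all leaves.

\subsection{Reduction along the wires}

We call an operator \emph{filtered} if it preserves the sections of $F_-$ and those of $F_0$, for each wire separately. The transpose of a filtered operator is filtered. By \eqref{eq.filtered}, a filtered local operator of degree $-1$ has norm at most $C_ir(i)$ near $W_i$, for $\fg$. By \eqref{eq.sparse}, it is bounded.

Let $\tau_Z$ be the constant top form of integral one on $Q$, pulled back to the node of $Z$ and extended by zero. It is closed and light.

\begin{lemma}\label{lem.wire}
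There are filtered local operators $K$ and $R=1-[d,K]$, and light forms $\tau_Y$, with the following properties.
\begin{enumerate}[\rm(a)]
\item $\tau_Y$ is supported in the link of $Y$ and the adjacent nodes. On the link it is the pull-back of the constant top form $\nu$ of integral one on $Q'$. Moreover, $d\tau_Y=\sum\pm\tau_Z$, with one term for each component of $\partial Y$.
\item $R$ maps the light forms of the $p$-wire into the span of its forms $\tau_Z$ and $\tau_Y$.
\item $R^ts^*u=s^*u$ for every form $u$ on $\RR$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be one of the connected manifolds $Z$ or $Y$. Let $k_L\colon L^2\Lambda^1(L)\to H^1(L)$ be bounded, with $k_Ldf=f-\bar f$, where $\bar f$ is the mean of $f$. Extend $k_L$ by zero to the other degrees, and let it act along the leaves of $L\times\RR^\bullet$. Then $[d,k_L]=[d_L,k_L]$ is bounded and preserves the bidegree. For a form $\omega$, let $\bar\omega$ be the leafwise mean of its component of leaf degree zero. The map $\omega\mapsto\bar\omega$ commutes with $d$. Let $\chi$ and $\chi'$ be cutoffs that equal one near $Q$ and $Q'$ and are supported in slightly larger cubes. We define four operators $K_\kappa$, each summed over all nodes or all links, and we set $R_\kappa:=1-[d,K_\kappa]$.

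First, let $K_1:=\chi k_Z$. Then $R_1=1-\chi[d_Z,k_Z]-d\chi\wedge k_Z$. Both operators act within each copy of $Z$, and they do not increase the leaf degree in nodes or in links. So they are filtered. If $\omega$ is light, then $R_1\omega$ is constant along $Z$ in and near the nodes.

Second, let $Y^+$ be $Y$ with a short collar added inside the nodes. Choose an operator $\mathrm e$ from functions on $Y$ to functions on $Y^+$ that vanish near $\partial Y^+$, bounded on $L^2$ and on $H^1$. We require that $\mathrm ef$ be constant along $Z$ on $Y^+\smallsetminus Y$, and that $\mathrm ef=f$ on $Y$ if $f$ is constant along $Z$ where $\chi=1$. It is obtained by averaging over $Z$ near $\partial Y$, reflecting, and cutting off. Let $K_2:=\chi'\,\mathrm e\,k_Y$. Then
\[
[d,K_2]=\chi'\big(\mathrm e\,k_Yd_Y+d_Y\,\mathrm e\,k_Y\big)+d\chi'\wedge\mathrm e\,k_Y
\]
is bounded. The values of both operators have leaf degree zero in the nodes, and leaf degree at most $1<\dim Y$ in the links. Light forms are mapped to light forms. So $K_2$ and $R_2$ are filtered. If $\omega$ is light, then $R_2R_1\omega$ is a pull-back from $Q'$ on each link and a pull-back from $Q$ on each node.

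Third, let $T$ be a bounded operator on the forms supported in $Q'$ such that $[d,T]=1-\nu\int$. It exists by Hodge theory with relative boundary conditions. Let $\phi$ fold the larger cube onto $Q'$ by reflections in the faces. The push-forward $\phi_*$ is bounded on $L^2$ and commutes with $d$. Let $K_3\omega:=\mathrm e(1)\,T\phi_*(\chi'\bar\omega)$. Then $[d,K_3]$ is bounded, and both operators take only light values. If $\omega$ is light, then $R_3R_2R_1\omega$ is a combination of the forms $\mathrm e(1)\nu$, plus pull-backs from $Q$ supported in the nodes.

Fourth, let $K_4\omega:=T\phi_*(\chi\bar\omega)$, where $T$, $\phi$ and the mean now refer to a node. Again only light values occur. The operator $R_4$ maps a pull-back from $Q$ supported in the node to a multiple of $\tau_Z$.

Set $R:=R_4R_3R_2R_1$, $K:=K_1+K_2R_1+K_3R_2R_1+K_4R_3R_2R_1$, and $\tau_Y:=R_4(\mathrm e(1)\nu)$. This gives (b). Part (a) follows from $d\tau_Y=R_4(d\,\mathrm e(1)\wedge\nu)$. At each point, the values of each $K_\kappa$ are annihilated by a non-zero vector tangent to the level set of $s$. Hence $(K\omega,s^*u)=0$ for all $\omega$ and $u$, which gives (c).
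\end{proof}

\subsection{Reduction to the cohomology of cross-sections}

We choose forms that depend linearly on $y\in H^*(\Sigma_i)$ and on $w\in H^*(W_i)$, as follows. The form $e_i(y)$ is closed, is compactly supported in $N_i$, and represents $y\in H^{*+1}_c(N_i)$. The form $v_i(w)$ is compactly supported in $U_i:=N_{i-1}\cup W_i\cup N_i$, represents $w$ outside the collars, and satisfies
\begin{equation}\label{eq.dv}
dv_i(w)=e_{i-1}(w|_{\Sigma_{i-1}})-e_i(w|_{\Sigma_i}).
\end{equation}
Their locally finite sums form a complex $\maA$. By \eqref{eq.split}, it is the direct sum of subcomplexes $\maA(A^k)$ and $\maA(B^k)$, $0\le k\le m$. For $0\le p\le m/2$, let
\[
\maS_p:=\maA(A^p),\qquad\maT_p:=\maA(B^{m-p}),\qquad\maS:=\bigoplus\maS_p,\qquad\maT:=\bigoplus\maT_p .
\]
On these summands we make special choices.

For $\maT_p$ with $p\ge1$ we use the forms $\tau_Z$ and $\tau_Y$. For $\maT_0$ we use forms supported in $\DD\times\RR$, with $e_i$ supported where $|s-i|<\frac1{10}$. This leaves the forms $v_i(w)\in\maT_{m/2}$ with $i$ exceptional, which we call \emph{exceptional forms}. In the collars, we take them to be combinations of the constant top forms on the cubes $[-1,1]^q$, multiplied by functions of $s$. In between, we extend them as closed forms. We then add closed forms supported outside the collars, so as to make them orthogonal to the forms $v_i(w')\in\maT_{m/2-1}$. This is possible by Poincar\'e duality on $W_i$. Any two light forms are orthogonal, and all other pairings vanish because of degrees or supports. Hence $(\maT,\maT)=0$.

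For $\maS$, let $\phi_i(s)$ rise from $0$ to $1$ inside $(i+\frac18,i+\frac14)$. Fix closed representatives on each $\Sigma_i$, and let $\xi_x$ be a closed representative of $x\in A_i$ on $U_i$ that is their pull-back on the collars. Set $e_i(x):=d\phi_i\wedge\xi_x$ and $v_i(x):=(\phi_{i-1}-\phi_i)\xi_x$. For $y\in B_i$,
\begin{equation}\label{eq.dual}
\big(e_i(x),v_{i+1}(y)\big)=\pm\int_{\Sigma_i}xy,\qquad\big(v_i(x),e_i(y)\big)=\pm\int_{\Sigma_i}xy .
\end{equation}
The only other pairings between $\maS$ and $\maT$ are those of $v_i(x)$ with forms $v_i$ and $v_{i+1}$. We remove them by adding to $v_i(x)$ closed forms $e_{i-1}(x')$ and $e_i(x'')$ from $\maS$.

Now $\maS$ and $\maT$ have dual bases. Let $\Pi_\maS$ be the projection onto $\maS$ along $\maT^\perp$, and set
\[
\Pi_\maT:=\Pi_\maS^t(1-\Pi_\maS),\qquad\Pi:=1-\Pi_\maS-\Pi_\maT .
\]
These are local operators that commute with $d$. Since $\maT$ is isotropic, $\Pi$ is the projection onto $(\maS\oplus\maT)^\perp$ along $\maS\oplus\maT$. Note that $\maS_0$ consists of forms $s^*u$, and that $(\maS_0,\maS)=0$. The latter holds by degree, or because $ds\wedge ds=0$ if $n=3$.

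\begin{lemma}\label{lem.model}
There is a local operator $K_0$ such that $P:=1-[d,K_0]$ is local and takes values in $\maA$.
\end{lemma}

\begin{proof}
Let $V$ be $U_i$ or $V_i:=U_i\cup U_{i+1}$. Let $\maA_V$ be the span of the forms $e$ and $v$ that belong to the collars and cobordisms in $V$. The complex of $L^2$-forms supported in $\overline V$ computes $H^*_c(V)$. The exact sequence for the collars and their complement shows that $\maA_V$ computes it too. The quotient by the finite-dimensional complex $\maA_V$ is thus an exact Hilbert complex. Its contraction gives a bounded operator $K_V$ that vanishes on $\maA_V$, such that $P_V:=1-[d,K_V]$ is bounded and takes values in $\maA_V$.

Let $\psi_i$ be a partition of unity subordinate to the $U_i$, and let $\vartheta_i:=d\psi_i|_{N_i}$. Set $\Gamma_i\omega:=(K_{U_i}-K_{U_{i+1}})(\vartheta_i\wedge\omega)$. Then
\[
\Big[d,\sum K_{U_i}\psi_i\Big]=1-\sum P_{U_i}\psi_i-\sum\Gamma_i .
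\]
The operator $d\Gamma_i-\Gamma_id$ takes values in $\maA_{V_i}$, so $[d,K_{V_i}\Gamma_i]=(1-P_{V_i})\Gamma_i$. We take $K_0:=\sum K_{U_i}\psi_i+\sum K_{V_i}\Gamma_i$.
\end{proof}

We now solve the recursion \eqref{eq.dv}. Let $h$ vanish on the forms $v_i$ and on $\maS_0\oplus\maT_0$. For the other classes $x\in A_k$ and $y\in B_k$, let
\begin{equation}\label{eq.h}
h\,e_k(x):=-\sum_{i\le k}v_i(a^{k-i}x),\qquad h\,e_k(y):=\sum_{i>k}v_i(b^{i-1-k}y).
\end{equation}
The powers denote compositions of the maps from Subsection~\ref{ssec.split}. These maps are the identity at non-exceptional indices, so the coefficients are bounded by $C_{\max(i,k)}$. Only indices $\ge2$ occur. We have $[d,h]=1$ on all summands of $\maA$ other than $\maS_0$ and $\maT_0$.

\subsection{The main estimate}

\begin{proposition}\label{prop.almost}
There is an operator $H$, bounded for $\fg$, such that $1-[d,H]$ is a locally finite sum of rank one operators of the forms $(\,\cdot\,,\gamma)\,s^*u$ and $(\,\cdot\,,s^*u)\,\gamma$.
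\end{proposition}

\begin{proof}
Let $P'$ be the part of $P$ with values in the summands of $\maA$ other than $\maS$ and $\maT$. Then $\Pi P=\Pi P'$. Let $K'$ be the transpose of $K$, with signs chosen so that $R^t=1-[d,K']$. Set
\[
H:=K+K'R+R^t\big(h\,\Pi_\maS+h\,\Pi_\maT+\Pi(K_0+hP')\Pi\big)R .
\]
Then $1-[d,H]=R^t\Pi_0R$, where $\Pi_0$ is the part of $\Pi_\maS+\Pi_\maT$ with values in $\maS_0\oplus\maT_0$. This operator has the stated form, by Lemma~\ref{lem.wire}(c) and because $(\maS_0,\maS)=0$.

It remains to bound $H$. The terms $K$ and $K'R$ are filtered, local and of degree $-1$, hence bounded. The transpose of Lemma~\ref{lem.wire}(b) says that
\begin{equation}\label{eq.noheavy}
R^t\gamma\text{ has no heavy component on the $p$-wire if }(\gamma,\maT_p)=0 .
\end{equation}
So the values of $R^t\Pi$ have no heavy component, and $\Pi R$ vanishes on light forms. Near $W_i$, the operator $\Pi R$ therefore has norm at most $C_i$ from $\fg$ to $g$, and $R^t\Pi$ has norm at most $C_i$ from $g$ to $\fg$. In particular, the term with $K_0$ is bounded.

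Three terms containing $h$ remain. By \eqref{eq.h}, each is a sum of blocks indexed by pairs $i\le k$. A block maps forms near $W_k$ to forms near $W_i$, or conversely. Write $r_i:=r(i)$. We claim that its norm is at most
\begin{equation}\label{eq.block}
C_k\,(r_ir_k)^{1/2}\,(i/k)^{1/4},
\end{equation}
with an additional factor $k^{1/4}$ if $k$ is exceptional.

For the term with $hP'$, it is enough to work with $g$. On $\maA(A^l)$, $l>m/2$, the operator $h$ maps $(l+1)$-forms at $k$ to $l$-forms at $i$. Its blocks are bounded by
\[
C_k\,r_i^{n/2-l}\,r_k^{-(n/2-l-1)}=C_k(r_ir_k)^{1/2}(r_k/r_i)^{l-m/2}.
\]
On $\maA(B^l)$, $l<m/2$, it maps from $i$ to $k$, and we obtain the same bound with the exponent $m/2-l$. Both exponents are at least $\frac12$, and $r_k/r_i\le i/k$. This gives \eqref{eq.block}.

For the other two terms, let $1\le p\le m/2$. Let $v\in\maS_p$ be a basis form $v_i(x)$, and let $v'\in\maT_p$ be a basis form $v_k(y)$. By \eqref{eq.dual}, the blocks of $R^th\Pi_\maS R$ are combinations of the operators $(\,\cdot\,,R^tv')\,R^tv$. Those of $R^th\Pi_\maT R$ are combinations of the operators $(\,\cdot\,,R^t\tilde v)\,R^tv'$, where $\tilde v:=v-\Pi_\maS^tv$. The forms $v$ and $\tilde v$ are orthogonal to $\maT_{p'}$ for all $p'\ne p$. So \eqref{eq.noheavy} and \eqref{eq.metric} give
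\[
\|R^tv\|+\|R^t\tilde v\|\le C_i\,r_i^{n/2-p}\,\theta_p(i)=C_i\,r_i^{1/2}\,i^{1/4}.
\]
If $v'$ is not exceptional, then $R^tv'$ is a light $(m-p)$-form on the $p$-wire, so
\[
\|R^tv'\|\le C_k\,r_k^{n/2-m+p}\,\theta_p(k)^{-1}=C_k\,r_k^{1/2}\,k^{-1/4}.
\]
If $v'$ is exceptional, then $p=m/2$. Since $\maT$ is isotropic, \eqref{eq.noheavy} gives $\|R^tv'\|\le C_kr_k^{1/2}$. This proves the claim.

By \eqref{eq.sparse} and $r_k=1/(k\lambda(k))$, the bound \eqref{eq.block} is at most $C(ik)^{-1/2}(i/k)^{1/4}$. This kernel is bounded on $\ell^2$, by the Schur test with the sequence $i^{-1/2}$. The blocks with $k$ exceptional are bounded by $Ci^{-1/4}k^{-1/2}$. The sum of the squares of these numbers is at most $C\sum_ji_j^{-1/2}<\infty$. Hence $H$ is bounded.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.main}}

Let $\BB_1:=S^m\smallsetminus\DD$, and let $\BB_1\subset\BB_2\subset\BB_3$ be slightly larger concentric balls. Let $X:=S^m\times\RR$, with $r(s)^2$ times the product metric. Then $M\smallsetminus\{o\}$ is obtained from $X$ by replacing $\BB_1\times\RR$ with the complement $M^\circ$ of the tube. All wires lie in $M^\circ$.

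Let $G:=\RR^3\times\RR^{n-3}$, with the product of the metric of Theorem~\ref{thm.model} and the Euclidean metric. Here $r$ is viewed as a function of $t=t(s)$. The contraction of the first factor gives a contraction $H_G$ of $G$. Identify $\BB_3$ with a small ball in $D_0\times\RR^{n-3}$, and embed $\BB_3\times\RR$ in $G$ by
\[
(x,y,s)\longmapsto\big(t(s),x,r(s)y\big).
\]
Since $r'/r$ is bounded, the metrics of $G$ and $X$ are uniformly equivalent on $\BB_3\times\RR$. We may assume that they agree there.

Let $M^\#$ be obtained from $G$ by replacing $\BB_1\times\RR$ with $M^\circ$. The image of $\BB_3\times\RR$ is a tubular neighborhood of a straight ray in $\RR^n\smallsetminus\{0\}$, conical near the origin. So $M^\#$ is identified with $M$ by a homeomorphism that is a diffeomorphism away from $o$ and is bi-Lipschitz near $o$. The weighted metric of $M^\#$ is of the kind considered in Proposition~\ref{prop.realize}. For the proper function required there, we add to $\rho$ a function of the distance from $\RR^3\times\{0\}$ in $G$ that vanishes on the tube. It remains to find a contraction of $M^\#$.

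Let $T$ be a bounded operator on the forms on $\BB_2$ such that $1-[d,T]$ is the projection onto the constant functions. It acts on $\BB_2\times\RR$. Let $\chi$ be supported in $\BB_2$ and equal to one near $\overline\BB_1$. For a form $\omega$ on $X$ or on $G$, the form $\omega-[d,\chi T]\omega$ equals a pull-back $s^*u$ near $\overline\BB_1\times\RR$. We extend it by $s^*u$ to $M^\circ$ and call the result $\Phi\omega$. This defines operators $\Phi$ from $X$ to $M$ and from $G$ to $M^\#$. They commute with $d$. They are bounded by \eqref{eq.density}, because $s^*u$ has no heavy component.

Let $E:=\Phi\Phi^t$, on $M$ and on $M^\#$. The operator $1-E$ depends only on the restriction of a form to the common part $M^\circ\cup\big((\BB_2\smallsetminus\BB_1)\times\RR\big)$, and its values are supported there. It is the same operator on both manifolds.

On $X$ we have $\Phi s^*u=s^*u$. We also have $(\Phi\omega,s^*u)=(\omega,s^*u)$, because the values of $T$ have degree less than $m$ along $\BB_2$, and products of pull-backs from $\RR$ have degree less than $n$. Hence $Es^*u=s^*u$ on $M$. Since $E=E^t$, Proposition~\ref{prop.almost} gives
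\[
(1-E)^2=\big[d,(1-E)H(1-E)\big].
\]
Both sides live on the common part, so this identity also holds on $M^\#$. There we have $E=[d,\Phi H_G\Phi^t]$ as well. Since $1=(1-E)^2+(2-E)E$, the bounded operator
\[
H^\#:=(1-E)H(1-E)+(2-E)\,\Phi H_G\Phi^t
\]
satisfies $[d,H^\#]=1$ on the forms that vanish near $o$. These are dense in the graph norm of $d$, since $n\ge3$. Thus $H^\#$ is a contraction, and Proposition~\ref{prop.realize} gives a smooth complete metric on $M$ with invertible Hodge Laplacian. The converse was proved in Section~\ref{sec.top}. \qed

\begin{proof}[Proof of Corollary~\ref{cor.main}]
A contractible manifold satisfies (I), has one end, and its closed hypersurfaces bound compact regions. This gives (i). Intersection numbers in an open subset of $\RR^n$ can be computed in $\RR^n$, which gives (ii). In $N\times\RR$, compact cycles can be moved apart, and a closed, connected hypersurface is bordant to $\pm N$ or to zero. This gives (iii). In an open $3$-manifold, (I) says that the intersection numbers of closed oriented surfaces with loops vanish, which gives (iv).
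\end{proof}

\end{document}
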